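# The Bernstein theorem for special Lagrangian graphs of bounded slope fails in dimension five

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider the special Lagrangian equation
$$\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta\qquad\text{on }\mathbb R^n.\tag{1}$$
Must a smooth entire solution with bounded Hessian be a quadratic polynomial?

**Known results.** The answer is yes for $n\le4$, even if $D^2u$ is only bounded below. This follows from work of Fischer-Colbrie [FC], Yuan [Y1] and Nadirashvili–Vlăduţ [NV]; see [OY].

In higher dimensions the known Liouville theorems need a further hypothesis. Yuan treated convex solutions [Y1] and supercritical phases [Y2]. Warren and Yuan [WY] treated bounded Hessians with $3+\lambda_i^2+2\lambda_i\lambda_j\ge0$. Further results under convexity conditions are due to Ding [D], Ogden–Yuan [OY] and Mooney–Shankar [MS]. The non-quadratic smooth entire solutions known to me, such as those in [W, L], have unbounded Hessian.

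Recently Bhattacharya, Orriols and Skorobogatova [BOS] constructed a *singular* homogeneous solution in $C^{1,1}(\mathbb R^5)\setminus C^2$ by computer-assisted shooting. This leaves the Bernstein question open. There is no general smoothing theorem for special Lagrangian cones [HP], and a smoothing need not be a graph.

**Theorem 1.** *There is a real analytic function $u:\mathbb R^5\to\mathbb R$, not a quadratic polynomial, with*
$$\sum_{i=1}^5\arctan\lambda_i(D^2u)=0,\qquad \sup_{\mathbb R^5}|D^2u|<\infty .$$
*It is odd and $SO(3)$-invariant. As $t\to\infty$, $t^{-2}u(tx)$ converges to a nonzero homogeneous solution.*

Adding dummy variables and rescaling gives the following.

**Corollary 2.** *The statement "every smooth entire solution of (1) with bounded Hessian is quadratic" holds if and only if $n\le4$. The same is true with "Hessian bounded below". For $n\ge5$, a Hessian bound gives no interior modulus of continuity for the Hessian of smooth solutions.*

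**Method.** We use the symmetry of Cartan's cubic, as in [NTV, BOS]. Barriers in the style of Hardt–Simon [HS] give a viscosity solution lying between a plane and a cone. The difficulty is to show that it is smooth with bounded Hessian, because (1) has no interior Hessian estimate at subcritical phases.

The main new estimate confines the Gauss map of the reduced surface to a fixed hemisphere. We carry this estimate along a continuous family of problems in which the phase varies. The proof does not use the results of [BOS]. Its longest numerical step is a Riemann sum with 18 terms.

## 2. The reduced equation

Identify $\mathbb R^5$ with the traceless symmetric $3\times3$ matrices. An $SO(3)$-invariant function corresponds to a function $u$ on the plane of diagonal matrices that is even across the three lines $a_k=0$, where
$$a_1=x_2,\qquad a_2=\tfrac12(\sqrt3x_1-x_2),\qquad a_3=\tfrac12(\sqrt3x_1+x_2).$$
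The invariant function is $C^2$ if $u$ is [B]. Its Hessian eigenvalues are the two eigenvalues of $D^2u$ and the three numbers $a_k(Du)/a_k(x)$.

So (1) becomes $\psi+\arg P(z)=\Theta$ on the Lagrangian surface $z=x+iDu$ in $\mathbb C^2$. Here $\psi$ is the Lagrangian angle of the surface, and
$$P=4a_1a_2a_3=z_2(3z_1^2-z_2^2).$$

Write $z_j=r_je^{i\gamma_j}$ and
$$w=\frac{z_2}{z_1}=\sqrt R\,e^{-iB},\qquad B=\gamma_1-\gamma_2,\qquad\vartheta=2B-\pi,\qquad 3+Re^{i\vartheta}=\rho e^{i\eta}.$$
We always have $R<3$ and $|\eta|<90^\circ$. The equation reads
$$\psi+2\gamma_1+\gamma_2-\eta=\Theta.\tag2$$
Put $\chi=\psi-\gamma_1-\gamma_2$ and $H=\chi+B/2-\eta$. By (2), these are functions of $z$:
$$\chi=\Theta+\eta-3\gamma_1-2\gamma_2,\qquad H=\Theta-\tfrac52(\gamma_1+\gamma_2),\qquad \psi=\tfrac15(2\Theta+3\chi+2\eta-B).\tag3$$

Let $e=(\frac{\sqrt3}2,\frac12)$, $e'=(-\frac12,\frac{\sqrt3}2)$ and $M=\mathbb R_+e+i\mathbb Re'$.

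A **$\Theta$-sector** is a smooth oriented Lagrangian surface satisfying (2), parametrized by a closed planar sector minus its vertex, with the following two edges.

* The *axis* lies in $\{z_2=0\}$. Near it there are coordinates $(x_1,x_2)$, $x_2\ge0$, in which $z_1$ and $z_2/x_2$ are smooth, nonzero and even in $x_2$.
* The *boundary* lies in $M$.

On $M$ we have $a_2=\bar a_1$ and $a_3>0$. Hence, on the boundary,
$$\psi=\Theta,\quad\eta=2\gamma_1+\gamma_2,\quad\tan\gamma_2=-3\tan\gamma_1,\quad\gamma_1+\gamma_2=-\arcsin(\tfrac12\sin B).\tag4$$
There $w$ lies on the circle $G_0=0$, where $G_0=|w+1/\sqrt3|^2-4/3$. Set
$$\mathcal D=\{0\le B\le135^\circ,\ G_0\le0\},$$
and call its circular side *the arc*. On $\mathcal D$ we have $R<9/4$, and
$$\begin{aligned}&B\ge90^\circ:&&0\le\eta\le B-90^\circ;\\&B\le90^\circ:&&R\le1,\quad-9^\circ\le\eta\le0,\quad B/5-\eta\le21.1^\circ.\end{aligned}\tag5$$
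Since $|\eta|$ increases with $R$, the last two bounds need only be checked on the arc. There (4) gives the extreme values $-8.81\ldots^\circ$ and $21.04\ldots^\circ$, at $\tan^2\gamma_1=1/15$ and $1/7$ respectively.

### Maximum principles for functions of position

On a surface satisfying (2), let $\mathcal L=|P|^{-1}\operatorname{div}(|P|\nabla\,\cdot\,)$. The mean curvature vector is $i\nabla\psi$, so
$$\mathcal Lz=\overline{\partial\log P}.\tag6$$
Thus, for an ambient function $G$, the value of $\mathcal LG$ depends only on the point and the tangent plane.

Suppose $dG\ne0$. The Lagrangian planes with the angle prescribed by (2) form a $2$-sphere. Exactly one of them is annihilated by $dG$, namely the one containing $i\operatorname{grad}G$. Let $\Lambda_G(z)$ be the value of $\mathcal LG$ for that plane.

**Lemma 3.** *Off the axis, $\mathcal LG=\Lambda_G+O(|\nabla G|)$ locally. Hence $G$ has no interior local minimum where $\Lambda_G<0$, and $G$ obeys the strong maximum principle if $\Lambda_G\equiv0$.*

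*If $G$ is a smooth function of $(r_1,r_2^2,\gamma_1,\gamma_2)$ with $\partial_{\gamma_2}G\neq0$, then $\Lambda_G$ extends continuously to the axis, and both conclusions hold there too.*

*Proof.* The quantity $|\nabla G|$ is comparable to the distance from the tangent plane to the distinguished plane. This gives the first statement.

Near the axis use $\mathcal L'=\mathcal L+2\nabla\log r_2\cdot\nabla$. It is a smooth weighted Laplacian of the manifold $\{(z_1,z_2\sigma):\sigma\in S^3\}$, on which axis points are interior points.

Take the oriented orthonormal frame whose second vector points along $\nabla r_2$, and parametrize tangent planes by $p=\nabla\gamma_2\in\mathbb R^2$. The vectors $\xi_j=\nabla r_j+ir_j\nabla\gamma_j$ are
$$\xi_2=\big(0,\sqrt{1-r_2^2|p|^2}\big)+ir_2p,\qquad\xi_1=e^{i\chi}(\bar\xi_{2,2},-\bar\xi_{2,1}).$$
With (6), this shows that $\mathcal L'z_1$, $\mathcal L'(r_2^2)$ and $\mathcal L'\gamma_2=6\sin\vartheta/(r_1\rho)^2$ are smooth in $(r_j,\gamma_j,p)$ up to $r_2=0$. So is $\mathcal L'G$. At $r_2=0$, $\nabla G$ is an invertible affine function of $p$. Therefore $\mathcal L'G=\Lambda_G+O(|\nabla G|)$ up to the axis. ∎

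We use two kinds of test function.

First, let $G=c_1\gamma_1+c_2\gamma_2$. The distinguished plane is spanned by $(c_1/\bar z_1,c_2/\bar z_2)$ and $e^{i\psi}(-c_2/z_2,c_1/z_1)$. So (6) gives
$$r_1^2\Lambda_G=\frac{6(c_2-c_1R)\sin\vartheta}{\rho^2}-\frac{c_1c_2(c_1+c_2)}{c_2^2+c_1^2R}\sin2\chi.\tag7$$

Second, $\Lambda_G(z)=0$ whenever $G$ is constant on some solution of (2) through $z$. If a cone with unit link $\sigma(\tau)$ solves (2) with phase $\Theta'$, then each surface
$$\{\lambda\sigma(\tau):\operatorname{Im}(e^{i(\Theta'-\Theta)}\lambda^5)=\text{const}\}$$
solves it with phase $\Theta$ modulo $\pi$ (compare [H]). These surfaces pass through every nonzero complex multiple of the link. Consequently:

$(*)$ *If $G=G(w)$ is constant along the $w$-image of a cone of constant phase, then $\Lambda_G=0$ over that curve.*

### The Gauss map

Let $E$ be the unitary matrix whose columns $E_1,E_2$ form an oriented orthonormal tangent frame, so $\det E=e^{i\psi}$. Define $\mathbf n\in S^2$ and $F$ by
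$$S=e^{-i\psi}EE^T=\begin{pmatrix}n_3+in_1&-in_2\\-in_2&n_3-in_1\end{pmatrix},\qquad F=5n_1+\tfrac5{\sqrt3}n_2+3n_3.$$
Our hemisphere is $\{F\ge0\}$. Put
$$q(w)=45-90w^2-40\sqrt3\,w^3-15w^4+27i(1+w^2)^2=\frac{P^2}{z_1^4}\Big(\frac{5+3i}{a_1^2}+\frac{-5+3i}{a_2^2}+\frac{3i}{a_3^2}\Big).\tag8$$
The next lemma is a weighted Ruh–Vilms identity. Its forcing term does not depend on the tangent plane.

**Lemma 4.** *Off the axis there is a smooth real function $V$ such that*
$$\mathcal LF+VF=-\frac{|q|}{r_2^2\rho^2}\sin(\chi+B+2\eta+\arg q).$$

*Proof.* Let $Q=-\partial^2\log P=\sum_k da_k^2/a_k^2$ and $X=E^TQE$. Write the second fundamental form as $\nabla_kE=iEh_k$.

Differentiating (2) twice gives $\nabla^2\psi=\operatorname{Im}X-\sum_kh_k\nabla_k\log|P|$. By the Codazzi equation,
$$|P|^{-1}\sum_k\nabla_k(|P|h_k)=\operatorname{Im}X.$$
Let a circle denote the trace-free part. Then $\nabla_kS=2ie^{-i\psi}Eh_k^\circ E^T$, and $(h_k^\circ)^2$ is a real scalar matrix. Also
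$$2i\operatorname{Im}X^\circ=(\operatorname{Re}\operatorname{tr}X)I-\operatorname{adj}X-\bar X.$$
Hence, modulo real multiples of $S$,
$$\mathcal LS\equiv2ie^{-i\psi}E(\operatorname{Im}X^\circ)E^T\equiv-e^{i\psi}\operatorname{adj}Q-e^{-i\psi}\bar Q.$$
So the forcing term for $F$ is
$$-\operatorname{Im}\Big[e^{i\psi}\big(5(Q_{22}-Q_{11})+\tfrac{10}{\sqrt3}Q_{12}+3i\operatorname{tr}Q\big)\Big]=-\operatorname{Im}\big(e^{i\psi}z_1^4q/P^2\big).$$
This is the stated expression, because $\psi-2\gamma_2=\chi+B$. ∎

**Lemma 5.** *The polynomial $q$ has no zero in $\mathcal D$. For the branch with $\arg q(0)=\arctan\frac35$,*
$$h_1:=B+2\eta+\arg q>10^\circ,\qquad h_2:=\tfrac12B+3\eta+\arg q<102.5^\circ\qquad\text{on }\mathcal D.$$

*Proof.* We examine the three sides of $\mathcal D$.

*The side $B=0$.* Here $\operatorname{Re}q$ decreases to $0$ and $\operatorname{Im}q$ increases. So $h_1=h_2=\arg q\in[30^\circ,90^\circ]$.

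*The arc.* Normalize $a_1=e^{-iA}$, $a_2=e^{iA}$, $a_3=2\cos A$. The bracket in (8) equals
$$i\Big(10\sin2A+12\cos^2A-6+\frac3{4\cos^2A}\Big),$$
a positive multiple of $i$. So $\arg q=90^\circ-4\gamma_1\in[-180^\circ,90^\circ]$. By (4),
$$h_1=90^\circ+\gamma_1+\gamma_2\ge60^\circ,\qquad h_2=90^\circ+\tfrac52(\gamma_1+\gamma_2)\le90^\circ.$$

*The side $B=135^\circ$.* Here $\eta=\arctan(R/3)$ and $q=X+iY$, with
$$X=45-54R-20\sqrt6R^{3/2}+15R^2,\qquad Y=27-90R+20\sqrt6R^{3/2}-27R^2.$$
Both decrease on $[0,9/4]$, and $Y(0.4)<0<X(0.5)$, while $X(0.6)<0$. Thus $q\ne0$ and $\arg q\in(-180^\circ,90^\circ)$.

Where $X\ge0$, we have $h_1\ge45^\circ$. Where $X<0$, we have $2\eta>18.9^\circ$ and $\arg q>-141.4^\circ$, because
$$4X-5Y\ge R(254-441\sqrt R+195R)>0.$$
So $h_1>10^\circ$.

The bound on $h_2$ amounts to $3\eta+\arg q<35^\circ$. For $R\ge0.6$, use $\arg q<-90^\circ$ and $3\eta<111^\circ$. For $0.4\le R\le0.6$, use $\arg q<0$ and $3\eta\le R$. For $R\le0.4$, we have $3\eta\le R\le\arctan(1.06R)$, and $\tilde q=(1+1.06iR)q$ satisfies
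$$0.7\operatorname{Re}\tilde q-\operatorname{Im}\tilde q\ge4.5-15.6R-83.3R^{3/2}+161.5R^2\ge4.5-36.5R+78R^2>0.$$
Here we used $R^{3/2}\le R/4+R^2$. Since $\tan35^\circ>0.7$, the bound follows.

The branches of $\arg q$ on the three sides agree at the corners. By the argument principle, $q$ has no zero inside $\mathcal D$. So $h_1$ and $h_2$ are bounded harmonic functions of $w$, and the maximum principle finishes the proof. ∎

## 3. A family of cones

Parametrize the link of a Lagrangian cone by $R$. Then $\gamma_1'+R\gamma_2'=0$ and $\arg(w'/w)=\chi$. By (3), the phase is constant exactly when
$$R\vartheta'=-\tan\chi,\qquad R(\chi-\eta)'=\frac{3R-2}{2(1+R)}\tan\chi.\tag9$$
The second equation can be written $R\chi'=f-g\tan\chi$, where
$$g+if=\frac{2-3R}{2(1+R)}+\frac{Re^{i\vartheta}}{3+Re^{i\vartheta}}.$$
In the time $\log R$, the set $R=\chi=0$ is a line of equilibria with eigenvalues $1,0,-1$. Their strong unstable manifolds give solutions with $B(0)=b$ and $\chi(0)=0$, smooth in $(R,b)$.

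**Lemma 6.** *For $0\le b\le135^\circ$, this solution stays in $\mathcal D$ until it crosses the arc transversally. Up to that point:*

(a) *$\partial_bB>0$.*

(b) *If $b\le90^\circ$, then $B\le90^\circ$ and $\eta-1^\circ\le\chi\le0$. If $b\ge90^\circ$, then $B\ge90^\circ$ and $\chi\ge0$.*

(c) *Let $\Theta_b$ be the value of $\chi-\arcsin(\frac12\sin B)$ at the crossing. Then $\Theta_{135^\circ}>0$.*

*Proof.* With $s=\sqrt{1+R}$, set
$$W=\frac{R\rho}{s^5},\qquad j=\frac{2s^2(2s+1)}{3(s+1)^2},\qquad m(R)=\int_0^R\frac{r\,dr}{(1+r)^{5/2}}=\frac{R^2j}{s^5},\qquad k=\frac{3\sin\vartheta}{\rho\cos\chi}.$$
The function $j$ is increasing and concave in $R$, with $j(\frac12)<0.697$ and $j(2)<1.2$. Its tangent at $R=5/4$ gives $j\le0.55+0.33R$ on $[0,2]$.

Equation (9) gives $(W\sin\chi)'=km'$. If $\bar k(R)$ denotes the $dm$-average of $k$ on $[0,R]$, then
$$W\sin\chi=\int_0^Rk\,dm,\qquad\rho\sin\chi=Rj\bar k.\tag{10}$$

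The variation $\xi=\partial_b\vartheta$ satisfies
$$(RW\cos^3\!\chi\;\xi')'=-\frac WR(f_\vartheta\cos\chi-g_\vartheta\sin\chi)\xi,\qquad|g_\vartheta+if_\vartheta|=\frac{3R}{\rho^2}.$$
Integrating gives
$$|\xi'(R)|\le J(R)\sup_{[0,R]}|\xi|,\qquad J=\frac{j}{\rho\cos^3\chi}\,\sup_{[0,R]}\frac3\rho.$$
Therefore $\xi$ has no zero as long as $\int J<1$.

For $b=90^\circ$ the solution is $\vartheta=\chi=0$. We continue from it in $b$, on $0\le R\le1$ for $b<90^\circ$ and on $0\le R\le2$ for $b>90^\circ$. Assuming $\vartheta$ has the sign of $b-90^\circ$, we bound $\chi$ and prove $\int J<1$. Then $\xi>0$ preserves that assumption.

*Case $b\le90^\circ$.* By (10), $\chi\le0$. Since $\int_{2/3}^1\frac{3r-2}{2r(1+r)}dr<0.051$, equation (9) gives
$$\chi\ge\eta-0.051\max_{[0,R]}\tan|\chi|.$$
As $|\eta|\le\arcsin\frac13$, continuity gives $|\chi|<21^\circ$. With $\rho\ge2$ we get $J<0.82$. Inside $\mathcal D$, (5) improves the bound to $\chi\ge\eta-1^\circ$.

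*Case $b>90^\circ$.* By (10), $\chi\ge0$, so $0<\vartheta\le90^\circ$. Put $c=\cos\vartheta$ and $y=\tan\chi/(R\sin\vartheta)$. Then $y(0)=1/6$ and
$$c'=(1-c^2)y,\qquad Ry'=\sec^2\!\chi\,(3\rho^{-2}-gy)-y+Rcy^2.$$
On $[0,2]$,
$$(1+g)\rho^2=\frac{5\rho^2}{2(1+R)}-\frac{9-R^2}2<20,$$
so $y$ cannot fall to $0.15$. Thus $c\ge\tanh(0.15R)\ge R/7$ and $\rho^2\ge9+13R^2/7$.

The inequality $k\le1$ is equivalent to $\rho\sin\chi\le R+3c$, and it holds for small $R$. As long as it holds, (10) gives $\rho\sin\chi\le1.2R<R+3c$. Hence it holds throughout, and
$$\sin\chi\le Rj/\rho<0.6.\tag{11}$$
So $J\le0.34$, $0.44$, $0.65$ on $[0,1]$, $[1,1.5]$, $[1.5,2]$ respectively, and $\int J<1$.

For $R\ge1$, the condition $G_0\le0$ reads $c\le1-\frac{3(R-1)^2}{2R}$. This fails at $R=2$.

In both cases the curve therefore reaches the arc. At any crossing, its angle with the outward normal is $\chi-\arcsin(\frac12\sin B)$, which is acute. So the crossing is unique and transversal. This proves (a) and (b).

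*Proof of (c).* Now $c(0)=0$, and (11) gives
$$c'\le\frac{j\sqrt{1-c^2}}{\sqrt{9+R^2+6Rc-R^2j^2}}.$$
We claim that
$$c\le\bar c:=\max(0.233R,\ 0.285R-0.052)\quad\text{on }[0,1.8].$$
On $[0,1]$ we have $c'\le j/3$, so $c\le Rj(\frac12)/3<0.233R$. At a contact point in $[1,1.8]$, we have $c'<0.285$ provided
$$j^2(1-\bar c^2+0.285^2R^2)<0.285^2(9+R^2+6R\bar c).$$
The left side is at most $1.051(0.55+0.33R)^2$. The right side exceeds this by at least $0.413-0.407R+0.105R^2>0$. The claim follows. Since $\bar c(1.8)=0.461<7/15$, the crossing occurs in $(1.8,2)$.

As long as $\bar k\ge\sqrt3/2$, (10) gives
$$k\ge k_0:=3\Big(\frac{1-\bar c^2}{9+R^2+6R\bar c-\frac34R^2j^2}\Big)^{1/2}.$$
The function $k_0$ is decreasing, because $(R^2+6R\bar c)'\ge4.7R$ and $(\frac34R^2j^2)'\le3Rj^2\le4.4R$.

The table lists lower bounds for $10^3k_0(R)$ and for $10^5\Delta m$, where $\Delta m=m(R)-m(R-0.1)$.

| $R$ | .1 | .2 | .3 | .4 | .5 | .6 | .7 | .8 | .9 |
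|---|---|---|---|---|---|---|---|---|---|
| $10^3k_0$ | 998 | 994 | 987 | 977 | 966 | 952 | 937 | 921 | 904 |
| $10^5\Delta m$ | 426 | 1047 | 1424 | 1648 | 1774 | 1837 | 1857 | 1850 | 1825 |

| $R$ | 1.0 | 1.1 | 1.2 | 1.3 | 1.4 | 1.5 | 1.6 | 1.7 | 1.8 |
|---|---|---|---|---|---|---|---|---|---|
| $10^3k_0$ | 886 | 865 | 844 | 822 | 799 | 777 | 754 | 731 | 709 |
| $10^5\Delta m$ | 1788 | 1744 | 1696 | 1645 | 1594 | 1543 | 1492 | 1443 | 1395 |

The lower Riemann sum gives $\int_0^{1.8}k_0\,dm>0.2455$, while $m(1.8)<0.2804$. So the average of $k_0$ over every interval $[0,R]\subset[0,1.8]$ exceeds $0.875>\sqrt3/2$. Since $\bar k(0)=1$, the bound $k\ge k_0$ holds on all of $[0,1.8]$. Thus $W\sin\chi>0.2455$ at the crossing.

On the arc,
$$\tfrac12W\sin B=\frac{R(3-R)\sqrt{(3R-1)/2}}{(1+R)^{5/2}}.$$
This decreases on $[1.8,2]$ and is less than $0.2443$ at $R=1.8$. Hence $\sin\chi>\frac12\sin B$ at the crossing. ∎

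Multiply each cone by the unit complex number that puts its end on $M$. By (4), the result is a $\Theta_b$-sector $C_b$. The sector $C_0$ is the real wedge between $(1,0)$ and $e$.

We have $\Theta_0=0$ and $\Theta_b<0$ for $0<b\le90^\circ$. Let $\beta\in(90^\circ,135^\circ)$ be the first positive zero of $b\mapsto\Theta_b$. By (b),
$$\Theta_b\ge-40^\circ\ \text{ for all }b,\qquad\Theta_b\ge-30^\circ\ \text{ for }b\ge90^\circ.\tag{12}$$

By (a), the curves foliate a region of the $(R,B)$-plane. The foliation extends slightly past $b=0$ and past the arc. On this region let $\mathbf b(R,B)$ be the parameter of the curve through $(R,B)$, and let $\chi_*(R,B)$ be the value of $\chi$ on that curve.

## 4. The a priori estimate

Let $b\in[0,\beta]$. Call a $\Theta_b$-sector **good** (for $b$) if everywhere

* **(G1)** $w\in\mathcal D$, $\ 0\le\mathbf b\le b$, and $\chi\ge\chi_*$;
* **(G2)** $H\le77.5^\circ$ and $F\ge0$.

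**Proposition 7.** *On a good sector, $H<77.5^\circ$ and $F>0$. Moreover $G_0<0$ off the boundary, and $\nabla G_0\ne0$ on the boundary.*

*Proof.* *The function $H$.* On the boundary, $H\le75^\circ$ by (3) and (4). Suppose $H=77.5^\circ$ at some other point. Then $G=\gamma_1+\gamma_2$ has a minimum there, and $\chi=77.5^\circ-B/2+\eta$. By (5), $\chi\in[10^\circ,77.5^\circ]$, so
$$\sin2\chi\ge\sin20^\circ>\frac13\ge\frac{3(1-R^2)\sin\vartheta}{\rho^2}.$$
The last inequality holds because $\rho\ge3$ if $\vartheta\ge0$, and $R\le1$ if $\vartheta\le0$. By (7), $\Lambda_G<0$. This contradicts Lemma 3.

*The function $F$.* We have $-10^\circ\le\chi\le77.5^\circ-B/2+\eta$. Lemma 5 therefore gives
$$0<\chi+B+2\eta+\arg q<180^\circ.$$
By Lemma 4, $F$ has no interior zero. On the axis the tangent plane is diagonal, and $F=\sqrt{34}\sin(\chi+B+\arg q(0))>0$.

On the boundary, take $E_1=\cos t\,e+i\sin t\,e'$ tangent to it. Then $E_2=e^{i\psi}(i\sin t\,e+\cos t\,e')$, and
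$$F=\cos\psi\,\big(3\cos2t-\tfrac{10}{\sqrt3}\sin2t\big).\tag{13}$$
Along the boundary $\psi=\Theta_b$, so $\cos\psi\ne0$. At a boundary zero of $F$ the tangential derivative of $F$ vanishes, which forces $t'=0$. Hence $h_{111}=h_{112}=0$. Since $\psi$ is constant along the boundary, also $h_{122}=0$.

Only $h_{222}$ remains. It rotates $E_2$ by a phase and fixes $E_1$, so (13) gives $\nabla F=0$. This contradicts Hopf's lemma.

*The function $G_0$.* The half-plane $M$ is a cone of constant phase. By $(*)$ and Lemma 3, $\mathcal LG_0=O(|G_0|+|\nabla G_0|)$. Since $G_0<0$ near the axis, the strong maximum principle and Hopf's lemma give the claim. ∎

The cones $C_b$ satisfy (G1), and $C_0$ has $H=0$ and $F=3$. By Proposition 7 and continuity, **every $C_b$ with $0\le b\le\beta$ is good.**

On a good sector, (3), (5) and Lemma 6(b) give
$$\psi\ge\tfrac25\Theta-27^\circ\ \text{ where }B\ge90^\circ,\qquad\psi\ge\tfrac25\Theta-22^\circ\ \text{ where }B\le90^\circ.\tag{14}$$
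They also give
$$\psi\le46.5^\circ+\eta-B/2,\qquad H\ge-1^\circ,\qquad\gamma_{1,2}=\tfrac15(\Theta-H)\pm B/2.\tag{15}$$
Points with $B>90^\circ$ occur only if $b>90^\circ$. So (12) yields
$$-39^\circ\le\psi\le46.5^\circ,\qquad-24^\circ\le\gamma_1\le68^\circ,\qquad-91^\circ\le\gamma_2\le1^\circ.\tag{16}$$

Given angles $\delta_1,\delta_2$, put $d=\delta_1-\delta_2$. The projection $x_j=\operatorname{Re}(e^{-i\delta_j}z_j)$ has Jacobian
$$\tfrac12\big[\cos(\psi-\delta_1-\delta_2)+n_3\cos d+n_1\sin d\big].$$
For $0\le d\le90^\circ$ and $F\ge0$, this is at least
$$\tfrac12\big[\cos(\psi-\delta_1-\delta_2)-\cos\alpha\big],\qquad\alpha=\arcsin\Big(\sqrt{\tfrac3{127}}\,(3\cos d+5\sin d)\Big).\tag{17}$$

## 5. The continuity method

### A Dirichlet problem

In this section take $\delta_1=30^\circ$ and $\delta_2=-\arctan\frac1{3\sqrt3}$, and use the coordinates $x_j+iy_j=e^{-i\delta_j}z_j$.

Then $\delta_1+\delta_2<19.11^\circ$ and $\alpha>58.3^\circ$. By (16) and (17), a good sector is locally a graph $y=Dv(x)$, with $|D^2v|$ and $|y_j/x_j|$ bounded by a universal constant.

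The vector $\frac13e+ie'$ is vertical in these coordinates, so $M$ projects into a line. Each $C_b$ is therefore the gradient graph of a $2$-homogeneous function $U_b$ over one fixed sector in the first quadrant. The boundary condition $z\in M$ becomes the Dirichlet condition $v=U_0$.

Rotate this sector about the $x_1$-axis to get a circular cone $\mathcal K\subset\mathbb R^3$. The third Hessian eigenvalue of an axisymmetric function is $y_2/x_2=\tan(\gamma_2-\delta_2)$. So (2) becomes
$$\sum_{j=1}^3\arctan\lambda_j(D^2v)+\Psi(x,Dv)=\Theta\ \text{ in }\mathcal K,\qquad v=U_0\ \text{ on }\partial\mathcal K.\tag{18}$$
Here $\Psi=\delta_1+2\delta_2+2\gamma_1+\arg(3-w^2)$, with
$$w^2=e^{-2id}\,\frac{(x_2+iy_2)^2+(x_3+iy_3)^2}{(x_1+iy_1)^2}.$$

Modify $\arctan$ and $\Psi$ outside a neighbourhood of the values allowed on good sectors. We do this so that (18) is uniformly elliptic, and $\Psi$ is smooth, $O(2)$-invariant and homogeneous of degree zero on $\mathbb R^6\setminus\{0\}$. From now on (18) means the modified equation. It is invariant under the scaling $v_t(x)=t^{-2}v(tx)$.

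We use the following standard facts about viscosity solutions, on compact subsets of $\overline{\mathcal K}\setminus\{0\}$.

* **(R1)** The Dirichlet problem is solvable on truncated cones. Comparison, the strong maximum principle, Hopf's lemma and $C^{1,\alpha}$ estimates up to the lateral boundary all hold [IL, CC, SS].
* **(R2)** If solutions with converging phases converge uniformly to a smooth solution, then they are eventually smooth and converge in $C^2$. In the interior this is Savin's small perturbation theorem [S], with Hölder right side (see [SS] and [BOS, §4]). Near the boundary it follows from the $C^{2,\alpha}$ estimate of [SS, Theorem 1.3], which needs no convexity.
* **(R3)** Good solutions have uniform bounds on all derivatives. Near the boundary this again follows from [SS]. In the interior, unbounded third derivatives would give, after blow-up, a non-quadratic entire solution of (1) in $\mathbb R^3$ with bounded Hessian, contrary to [Y1].

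**Lemma 8.** *The function $\partial_bU_b$ is positive in $\mathcal K$, with nonzero normal derivative on $\partial\mathcal K\setminus\{0\}$. On $C_b$ write $\mathcal L=\partial_r^2+4r^{-1}\partial_r+r^{-2}\mathcal L_1$, where $r=|z|$. Then the second eigenvalue of $-\mathcal L_1$, for functions regular at the axis and zero at the boundary, exceeds $10$.*

*Proof.* Write $\partial_bU_b=r^2\varphi$. The normal velocity of $C_b$ is
$$i\nabla(r^2\varphi)=2\varphi\,iz+ir^2\nabla\varphi.$$
The term $2\varphi\,iz$ does not move $w$. By Lemma 6(a), $\nabla\varphi\ne0$ off the axis. So $\varphi$ is strictly monotone along the link, and it vanishes at the boundary.

At $b=0$, the inequality $\partial_bB>0$ says that $\varphi$ decreases away from the axis. By continuity, $\varphi>0$ for all $b$.

The linearization of (2) is $\mathcal L$, so $\mathcal L(r^2\varphi)=\partial_b\Theta_b$. Thus $\varphi-\frac1{10}\partial_b\Theta_b$ is annihilated by $\mathcal L_1+10$. Being strictly monotone, it has at most one zero on the closed link. Sturm comparison gives the eigenvalue bound. ∎

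### Connections between cones

A **gap** at level $\Theta$ is an interval $(b_1,b_2)\subset[0,\beta]$ with $\Theta_{b_1}=\Theta_{b_2}=\Theta$ and $\Theta_b<\Theta$ inside.

A **connection** for this gap is an axisymmetric viscosity solution of (18) with $U_{b_1}\le v\le U_{b_2}$, such that $v_t\to U_{b_1}$ as $t\to0$ and $v_t\to U_{b_2}$ as $t\to\infty$. We call it good if it is smooth away from the vertex and its graph is good for $b_2$.

**Lemma 9.**

(a) *Suppose $\Theta_b\le\Theta$ on $[b_1,b_2]$. An axisymmetric solution with $U_{b_1}\le v\le U_{b_2}$ is either some $U_b$ or a connection for a gap contained in $[b_1,b_2]$.*

(b) *Every gap has a connection.*

(c) *This connection is unique up to scaling.*

*Proof.* (a) Let $\mu(r)$ be the least $b\ge b_1$ such that $v\le U_b$ on $|x|=r$. By Lemma 8, $\mu$ is continuous under $C^1$ convergence. Each $U_b$ is a supersolution, so $\mu$ is nondecreasing. Let $b_-$ and $b_+$ be its limits at $0$ and $\infty$.

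If $\mu$ is constant, the strong maximum principle and Hopf's lemma give $v=U_\mu$. Applying this to limits of rescalings shows that $v_t\to U_{b_\pm}$ and $\Theta_{b_\pm}=\Theta$.

If $b<b_+$ and $\Theta_b=\Theta$, then $v\ge U_b$ on large spheres. Hence $v\geq U_b$ everywhere, and $b\le b_-$. This proves (a).

(b) For $b\in(b_1,b_2)$, solve (18) on $\mathcal K\cap\{\epsilon<|x|<1\}$ with boundary data $U_b$, and let $\epsilon\to0$. The limit is axisymmetric and lies between $U_{b_1}$ and $U_b$. As in (a), $\mu(0+)=b_1$.

As $b\uparrow b_2$, these solutions converge uniformly to $U_{b_2}$ by comparison. So the radius at which $\mu=(b_1+b_2)/2$ tends to zero. Rescale that radius to $1$, pass to a limit, and apply (a).

(c) We first show that any two connections $v,\tilde v$ are ordered. Suppose they differ, and set
$$N(r)=\sup_{|x|\le r}|v-\tilde v|=O(r^2).$$
By comparison, the supremum is attained on $|x|=r$. Fix a small $\epsilon>0$, and choose $r_k\to\infty$ such that $N(tr_k)\le t^{2+\epsilon}N(r_k)$ for all $t\ge1$.

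By (R2) and linear estimates, a subsequence of $(v-\tilde v)(r_k\,\cdot)/N(r_k)$ converges in $C^1_{\rm loc}$ to a nonzero solution of $\mathcal L\phi=0$ on $C_{b_2}$. This $\phi$ vanishes on the boundary, is bounded near $0$, and is $O(r^{2+\epsilon})$ at infinity.

An eigenvalue $\lambda$ of $-\mathcal L_1$ gives solutions of degree $\kappa$, where $\kappa(\kappa+3)=\lambda$. By Lemma 8, only the first eigenfunction occurs in $\phi$ if $\epsilon$ is small. So $\phi$ has a strict sign and a nonzero normal derivative. Thus $v-\tilde v$ has one sign on $|x|=r_k$ for large $k$, and therefore everywhere.

Now scale $\tilde v$ so that it equals $v$ at one interior point. The strong maximum principle gives $v=\tilde v$. ∎

**Proposition 10.** *Every connection at every level $\Theta\le0$ is good.*

*Proof.* There are no gaps at levels $\Theta\le\min_b\Theta_b$. So it suffices to prove the following two steps.

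*Step 1. If the statement holds at all levels below $\Theta$, then it holds at $\Theta$.*

Take a gap at level $\Theta$ with midpoint $\bar b$, and let $\Theta^j\uparrow\Theta$. For large $j$, $\bar b$ lies in a smaller gap at level $\Theta^j$. Normalize its connection by $\mu(1)=\bar b$.

By (R3), a subsequence converges smoothly to a good solution. By Lemma 9(a), the limit is a connection for the given gap. By Lemma 9(c), every connection for that gap is good.

*Step 2. If the statement holds at a level $\Theta<0$, then it holds at nearby levels.*

Let $v^j$ be connections for gaps $(b_1^j,b_2^j)$ at levels $\Theta^j\to\Theta$. By Lemma 9(a), every sequence of rescalings of the $v^j$ subconverges to a cone $U_b$ or to a connection at level $\Theta$. All such limits are good, and the convergence is in $C^2$ by (R2).

Apply this at the scale of any point where one of the following properties might fail. By Proposition 7, for large $j$ they hold at every point:

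* $v^j$ is smooth and solves the unmodified equation;
* $H<77.5^\circ$, $F>0$ and $G_0\le0$;
* $-o(1)\le\mathbf b\le\beta+o(1)$ and $\chi\ge\chi_*-o(1)$, uniformly as $j\to\infty$.

It remains to prove the exact inequalities in (G1).

Since $U_{b_1^j}\le v^j\le U_{b_2^j}$, each boundary point of the graph lies on the boundary of some $C_b$ with $b\in[b_1^j,b_2^j]$. At such a point, by (3),
$$\mathbf b=b,\qquad\chi-\chi_*=\Theta^j-\Theta_b\ge0.\tag{19}$$
By $(*)$ and Lemma 3, $\mathbf b$ obeys the strong maximum principle, including on the axis. It tends to $b_1^j$ at the vertex and to $b_2^j$ at infinity. Hence $b_1^j\le\mathbf b\le b_2^j$ everywhere.

Now put $\nu=\chi-\chi_*$. Along any solution of (9),
$$R\nu'=-(g-\partial_\vartheta\chi_*)(\tan\chi-\tan\chi_*),\qquad g-\partial_\vartheta\chi_*=1+O(R),\qquad R\,\mathbf b'=O(\nu).$$
A trajectory starting at $R_0>0$ with $|\nu|$ small therefore satisfies $|\nu(R)|\le C|\nu(R_0)|R_0/R$ for $R\ge R_0$. It stays in the foliated region until it crosses the arc. The smallness required does not depend on $R_0$.

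Let $I$ be the value of $\nu$ at that crossing, regarded as a function of the starting point. It is smooth, has $dI\ne0$, has the sign of $\nu$, and satisfies $|I|\le CR|\nu|$. Through (3), $I$ is a function of $z$ that is constant on cones of phase $\Theta^j$. Hence $\Lambda_I=0$.

For large $j$, $I$ is defined wherever $\nu\le0$ on the graph of $v^j$. It tends to zero at the axis, at the vertex and at infinity. It is nonnegative on the boundary by (19). By Lemma 3 it has no negative minimum. Therefore $\chi\ge\chi_*$, and $v^j$ is good. ∎

## 6. Proof of Theorem 1

The interval $(0,\beta)$ is a gap at level $0$. By Lemma 9 and Proposition 10, there is a good $0$-sector $\Sigma$ asymptotic to $C_0$ at the origin and to $C_\beta$ at infinity. We show that it is a graph over the real plane.

**The angle satisfies $|\psi|\le27^\circ$.** The lower bound is (14). Where $B\ge90^\circ$, (5) and (15) give $\psi\le24^\circ$.

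For the remaining points, consider
$$G=2\gamma_1+\gamma_2=\eta-\psi=\tfrac12B-\tfrac35H.$$
At a point with $G\le-27^\circ$ we have $B\le39^\circ$. Hence $R<\frac12$, $\sin\vartheta\le0$ and $36^\circ\le\chi\le77.5^\circ$ there. By (7), $\Lambda_G<0$ at that point.

No such point lies on the boundary, where $G=\eta\ge-9^\circ$. None lies near the origin or near infinity, since $G=0$ on $C_0$ and $B\ge90^\circ$ on $C_\beta$. By Lemma 3, there is no such point at all. So $\psi=\eta-G\le27^\circ$ where $B\le90^\circ$.

**The sector is a graph.** Apply (17) with $\delta_1=\delta_2=0$. Then $\alpha=\arcsin\sqrt{27/127}>27.4^\circ$, so the Jacobian of $x=\operatorname{Re}z$ has a positive lower bound on $\Sigma$.

By (15), $|\gamma_j|\le83^\circ$, so $|\operatorname{Re}z|$ is comparable to $|z|$. The projection is thus a proper, orientation-preserving local diffeomorphism into the punctured quadrant. It maps the two edges diffeomorphically onto the rays through $(1,0)$ and $e$. By degree, it is a diffeomorphism onto the wedge between these rays.

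Hence $\Sigma=\{x+iDu(x)\}$ with $D^2u$ bounded. Normalize $u(0)=0$. Since $\Sigma$ is asymptotic to $C_0$ at the origin, $D^2u(x)\to0$ as $x\to0$.

**Reflection.** Extend $u$ evenly across the axis. On the ray through $e$, the condition $z\in M$ gives $u=0$, and $\psi=0$ gives $\Delta u=0$. So the odd extension across this ray is $C^2$. Both reflections preserve the zero-phase equation.

Twelve copies of the wedge give a function $u\in C^2(\mathbb R^2)$ with bounded Hessian that is even across the lines $a_k=0$. By this symmetry,
$$|a_k(Du)/a_k(x)|\le\sup\|D^2u\|.$$
The corresponding $SO(3)$-invariant function on $\mathbb R^5$ is therefore a $C^2$ solution of (1) with $\Theta=0$ and bounded Hessian. It is odd, and it is real analytic by elliptic regularity.

Its blow-down is the homogeneous solution determined by $C_\beta$. This limit is nonzero, because $B=\beta\neq0$ on its axis. It is also odd, so it is not a quadratic form. Hence $u$ is not a quadratic polynomial. ∎
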